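\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\0}{{\bf o}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cN}{{\cal N}}
\newcommand{\Po}{{\cal P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lambda_{\rm slab}}
\newcommand{\lh}{\lambda_{\rm hub}}
\newcommand{\lra}{\leftrightarrow}
\def\E{{\mathbb{E}}}
\def\Pr{{\mathbb{P}}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}

\title{Slabs and hubs in the weight-dependent\\ random connection model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d\ge2$, give the points of a Poisson process in $\R^d$ independent weights, and join each pair with a probability that decreases with their distance and increases with their weights. We determine when the Grimmett--Marstrand theorem holds for this graph, assuming finite mean degree but nothing about the range. The critical intensity is always the smaller of two thresholds, one for percolation in a slab using edges of bounded length, and one for percolation through exceptionally heavy vertices. The slab theorem follows for the random connection model of infinite range and for the soft Boolean, scale-free and age-dependent models. In general, however, it is false. In every dimension we give a model with an infinite cluster at criticality, and with a supercritical interval in which there is no slab percolation and no giant component. For every model, the law of large numbers for the giant component sets in at the slab threshold.
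\end{abstract}

\section{Introduction and statement of results}

The theorem of Grimmett and Marstrand \cite{GM90} says that supercritical percolation on $\Z^d$ can be witnessed inside a two-dimensional slab. Much of our understanding of the supercritical phase rests on it. Faggionato and Hartarsky \cite{FH25} and Penrose \cite{P25} have recently proved it for random connection models of finite range. Penrose asks whether the restriction on the range can be removed, and also raises the extension to marked vertices.

Long edges and marks occur together in the usual spatial models of scale-free networks. In this paper we treat both at once, for the weight-dependent random connection model \cite{GHMM22}. We show that there is just one way in which the slab theorem can fail, that it does not arise in the standard models, and that it does arise in others.

Here is the model. Let $d\ge2$, let $\|\cdot\|$ be an $\ell^p$ norm on $\R^d$, and let $|\cdot|$ be the $\ell^\infty$ norm, so that $|x|\le\|x\|\le d|x|$. Put $\Lambda_r:=[-r,r]^d$ and $\Lambda_r(x):=x+\Lambda_r$. A {\em vertex} is a pair $(x,w)\in\R^d\times[1,\infty)$, with location $x$ and {\em weight} $w$. Let $\cH_\la$ be a Poisson process of vertices with intensity measure $\la\nu$, where
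$$\nu(dx\,dw):=dx\,w^{-2}dw.$$
Any law of real marks is a nondecreasing image of this law of weights, so the choice is only a normalization. We identify a region $A\subseteq\R^d$ with $A\times[1,\infty)$.

A {\em connection function} is a measurable map $\phi:[0,\infty)\times[1,\infty)^2\to[0,1]$ that is nonincreasing in its first argument, is symmetric and nondecreasing in the other two, and satisfies
\begin{align}
&p_0:=\phi(r_0,1,w_0)>0\quad\mbox{for some } r_0>0,\ w_0\ge1;\label{e:A1}\\
&\int_1^\infty\!\!\int\phi(\|y\|,v,w)\,\nu(dy\,dw)\,v^{-2}dv<\infty.\label{e:A2}
\end{align}
Condition \eqref{e:A2} says that the mean degree is finite. Given a set ${\cal X}$ of vertices, form the graph $G({\cal X})=G({\cal X},\phi)$ by joining each pair $(x,v),(y,w)$ independently with probability $\phi(\|x-y\|,v,w)$.

Let $\0:=(0,1)$, and let $\theta(\la)$ be the probability of the event $\{\0\lra\infty\}$ that $\0$ lies in an infinite cluster of $G(\cH_\la\cup\{\0\})$. Let $\la_c(\phi,A)$ be the infimum of those $\la$ for which $G(\cH_\la\cap A,\phi)$ has an infinite cluster with positive probability, and put $\la_c:=\la_c(\phi,\R^d)$. Set
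$$S_M:=\R^2\times[-M/2,M/2]^{d-2},\qquad \phi^M(r,v,w):=\phi(r,v,w){\bf 1}_{\{r\le M\}},$$
and define
$$\ls:=\lim_{M\to\infty}\la_c(\phi^M,S_M)\ \ge\ \la_c.$$
The identity $\la_c=\ls$ thus contains both the slab theorem and the {\em truncation property}. When $d=2$ it asserts only the latter.

Call a vertex $(y,w)$ a {\em hub} if $w\ge|y|^d$. Roughly, a hub is as heavy as any vertex nearer to the origin; the mean number of hubs in $\Lambda_{2r}\setminus\Lambda_r$ is the same for all $r\ge1$. Let $\cC_r$ be the cluster of $\0$ in $G((\cH_\la\cap\Lambda_r)\cup\{\0\})$, and let $H_r$ be the number of hubs outside $\Lambda_{2r}$ with a neighbour in $\cC_r$. Define
$$\lh:=\inf\{\la>0:\liminf_{r\to\infty}\Pr[H_r>0]>0\},$$
with $\inf\varnothing:=\infty$. Our main result is as follows.

\begin{Theorem}\label{t:main}
For every $d\ge2$ and every connection function,
$$\la_c=\min(\ls,\lh).$$
Moreover, if $\la<\ls$ and $\theta(\la)>0$, then conditionally on $\{\0\lra\infty\}$ we have $H_r\to\infty$ in probability as $r\to\infty$.
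\end{Theorem}

The hubs can often be ruled out by inspection of $\phi$.

\begin{Theorem}\label{t:suff}
We have $\la_c=\ls$ under either of the following conditions.

(a) For every $\la>0$,
\begin{equation}\label{e:nohub}
\limsup_{r\to\infty}\Pr[\mbox{\rm no hub outside $\Lambda_{2r}$ has a neighbour in $\cH_\la\cap\Lambda_r$}]>0.
\end{equation}

(b) There exist $\gamma\in[0,1)$ and $A\ge1$ such that
\begin{equation}\label{e:scale}
\phi(t^{\gamma/d}r,v,tw)\le A\,\phi(r,v,w)\qquad\mbox{for all } r>0,\ t\ge1,\ v\le w.
\end{equation}
\end{Theorem}

Condition (b) holds when $\phi$ does not depend on the weights. This answers the question of \cite{P25} for every nonincreasing integrable connection function. More generally, (b) holds for
$$\phi(r,v,w)=\rho\bigl(r^d(v\vee w)^{-\gamma}(v\wedge w)^{-\alpha}\bigr),\qquad 0\le\gamma<1,\quad 0\le\alpha<2-\gamma,$$
with any nontrivial nonincreasing integrable profile $\rho$. This family includes the soft Boolean model ($\alpha=0$), continuum scale-free percolation ($\alpha=\gamma$) and the age-dependent random connection model ($\alpha=1-\gamma$).

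Condition (a) holds whenever there is a nondecreasing function $R$ with
\begin{equation}\label{e:range}
\phi(r,v,w)=0\quad\mbox{for } r>R(v\vee w)
\end{equation}
and $\int_1^\infty R(w)^dw^{-2}dw<\infty$. Indeed, the heavier end $(x,w)$ of an edge from $\Lambda_r$ to $\Lambda_{2r}^c$ has $R(w)\ge\max(r,|x|/2)$, and the mean number of such vertices tends to zero. The next theorem shows that this moment condition is exactly the right one. We write $L_j(s)$ for the order of the $j$th largest component of $G(\cH_\la\cap\Lambda_s)$.

\begin{Theorem}\label{t:counter}
Let $d\ge2$.

(a) Let $R$ be positive and nondecreasing, with $\int_1^\infty R(w)^dw^{-2}dw=\infty$. Then there is a connection function satisfying \eqref{e:range} such that $\theta(1)>0$, while $\la_c(\phi^M,\R^d)\ge2$ for all $M$ and, if $d\ge3$, also $\la_c(\phi,S_M)\ge2$ for all $M$.

(b) There is a connection function for which the conclusions of (a) hold, $\la_c=1$, and $s^{-d}L_1(s)\to0$ in probability as $s\to\infty$ for every $\la\le2$. In particular, $\theta(\la_c)>0$.
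\end{Theorem}

The simplest failure of the slab theorem is the model in which $(x,v)$ and $(y,w)$ are joined if and only if
\begin{equation}\label{e:simple}
\|x-y\|^d\le\min\bigl(v\vee w,\,(v\wedge w)^2\bigr),
\end{equation}
for which $\la_c=0<\ls$. In Section \ref{s:counter} we also show that neither condition of Theorem \ref{t:suff} can be relaxed: we cannot allow $\gamma=1$, nor allow the probability in \eqref{e:nohub} to tend to zero, however slowly.

In Section \ref{s:giant} we turn to the {\em giant component}. For every connection function, the density of the largest component in a box converges to that of the infinite cluster if $\la>\ls$, and does not if $\la_c<\la<\ls$.

For long-range percolation without weights, the truncation property was proved under various tail conditions by Meester and Steif \cite{MS96}, Berger \cite{Be02} and B\"aumler \cite{Ba23}. Very recently M\"onch \cite{M26} proved it for all summable kernels with connected support on transitive graphs of superlinear growth; see \cite{HST26} for non-summable kernels. The unweighted case of Theorem \ref{t:suff} is a continuum counterpart of M\"onch's theorem, obtained by a different method. With weights and unbounded range, the closest results we know are those of Dembin and Tassion \cite{DT22} for the Boolean model with finite $d$th moment, and of M\"onch \cite{M23} for the weak decay regime, where long edges are polynomially abundant.

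Theorem \ref{t:counter} shows that these results do not extend to general weights. Nor does the continuity of the phase transition, now known for Bernoulli percolation on $\Z^d$ (see \cite{Go26} and its references). Discontinuous transitions with independent edges were known on $\Z$ \cite{AN86} and on the hierarchical lattice \cite{BH25}. Our examples are subgraphs, with finite mean degree, of Boolean models that cover all of space. Their analysis uses the renormalization of Gou\'er\'e \cite{Go08} and a covering argument in the spirit of Shepp \cite{Sh72}. We do not decide here whether $\theta(\la_c)=0$ whenever $\la_c<\lh$.

The idea of the proof of Theorem \ref{t:main} is that an infinite cluster has many ways out of a large box. If many of them lead to nearby vertices, we adapt the seeds, steering and sprinkling of \cite{GM90} (Section \ref{s:near}). If many lead to distant vertices that are not too heavy, they may be spread thinly over a great many scales. The main new step (Section \ref{s:far}) is an algorithm that concentrates them on a single scale, by repeatedly doubling the cluster. In both cases we obtain percolation in a slab, and only the hubs remain.

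\section{Preliminaries and lemmata}

For a finite set $C$ of vertices, define
$$f_C(y,w):=1-\prod_{(x,v)\in C}\bigl(1-\phi(\|x-y\|,v,w)\bigr),\qquad e_C(A):=\int_Af_C\,d\nu .$$
By \eqref{e:A2} and monotonicity, $e_C(\R^d)<\infty$. In a fresh Poisson process of intensity $\la$, the neighbours and the non-neighbours of $C$ form independent Poisson processes of intensities $\la f_C$ and $\la(1-f_C)$; intensities are always relative to $\nu$. Iterating this gives the usual {\em sequential construction} of a cluster \cite{MPS97}. We regard $\Z^2$ as a subset of $\R^d$, and write $e_1,e_2$ for its unit vectors.

We use the following standard facts.
\begin{itemize}
\item Decreasing events are positively correlated. This {\em Harris--FKG inequality} follows from its Poisson version \cite[Theorem 20.4]{LP} and Harris's inequality for the edges given the vertices.
\item A stationary marked random connection model with finite mean degree is ergodic. If it is irreducible, it has at most one infinite cluster, by a theorem of Chebunin and Last \cite{CL24}. Irreducibility means that any two given vertices lie in the same cluster with positive probability, and holds here by \eqref{e:A1}.
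\item By \eqref{e:A1} and ergodicity, $\theta(\la)>0$ if and only if $G(\cH_\la)$ has an infinite cluster almost surely. In that case $\Pr[\Lambda_m\lra\infty]\to1$ as $m\to\infty$.
\item Suppose that an exploration from the origin of $\Z^2$ tests each site (or bond) at most once, and that each test succeeds with conditional probability at least $p$ given the past. Then the set reached dominates the cluster of the origin in site (or bond) percolation with parameter $p$; see \cite[Lemma 1]{GM90}.
\end{itemize}

For $r\ge m$, let $\cC_{m,r}$ be the union of the clusters of $G(\cH_\la\cap\Lambda_r)$ that meet $\Lambda_m$.

\begin{Lemma}\label{l:exits}
For all $m,D>0$, we have $\Pr[\Lambda_m\lra\infty,\ e_{\cC_{m,r}}(\Lambda_r^c)\le D]\to0$ as $r\to\infty$.
\end{Lemma}
\begin{proof}
Given $G(\cH_\la\cap\Lambda_r)$, the set $\cC_{m,r}$ has no neighbour outside $\Lambda_r$ with probability $\exp(-\la e_{\cC_{m,r}}(\Lambda_r^c))$. This is therefore a lower bound for the conditional probability of $\{\Lambda_m\lra\infty\}^c$. By L\'evy's zero-one law, the latter tends to zero on $\{\Lambda_m\lra\infty\}$.
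\end{proof}

Next comes our form of sprinkling. Given disjoint finite sets $\xi,\Sigma$ of vertices, a {\em bridge} in ${\cal X}$ is a path from $\xi$ to $\Sigma$ that has at least one interior vertex, and has all its interior vertices in ${\cal X}$.

\begin{Lemma}\label{l:sprinkle}
Let $0<\eta\le\la$, let $U\subset\R^d$ be bounded, and let $\psi$ be the probability that there is no bridge in $\cH_\la\cap U$. Let $\cN$ and $\cN'$ be independent Poisson processes on $U$, with intensities $\eta f_\xi$ and at least $\la(1-f_\xi)$ respectively. Then the probability that $G(\cN\cup\cN'\cup\Sigma)$ contains no path from $\cN$ to $\Sigma$ is at most $\psi^{\eta/\la}$.
\end{Lemma}
\begin{proof}
We may assume that $\cN'$ has intensity exactly $\la(1-f_\xi)$. Let $\Sigma^+$ be the union of the clusters of $G(\cN'\cup\Sigma)$ that meet $\Sigma$, and put $J:=\int_Uf_\xi f_{\Sigma^+}\,d\nu$. A path exists if and only if some vertex of $\cN$ is adjacent to $\Sigma^+$, so the probability in question is $\E e^{-\eta J}$. Splitting $\cH_\la\cap U$ into neighbours and non-neighbours of $\xi$ shows likewise that $\psi=\E e^{-\la J}$. Now apply Jensen's inequality.
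\end{proof}

\section{First algorithm: nearby exits}\label{s:near}

Write ${\bf P}_p$ for bond percolation on $\Z^2$ with parameter $p$.

\begin{Proposition}\label{p:near}
Let $\mu>\la>0$, let $K\ge2$ be an integer, and let $\eps\in(0,\frac12)$. There exists $\eps_0=\eps_0(d,\la,\mu,K,\eps)>0$ with the following property. Suppose that, at intensity $\la$ and for some $m$,
\begin{equation}\label{e:hyp}
\liminf_{r\to\infty}\Pr[e_{\cC_{m,r}}(\Lambda_{Kr}\setminus\Lambda_r)\le D]<\eps_0\qquad\mbox{for all } D>0.
\end{equation}
Then $\mu\ge\ls$. Moreover there exists $N\ge1$ such that, for every connected $\Gamma\subseteq\Z^2$ containing $0$ and every $u\in\Gamma$,
\begin{equation}\label{e:conc}
\Pr[\Lambda_{2N}\lra\Lambda_{2N}(4Nu)\ {\rm in}\ G(\cH_\mu\cap\Gamma_N)]\ge(1-\eps)\,{\bf P}_{1-\eps}[0\lra u\ {\rm in}\ \Gamma],
\end{equation}
where $\Gamma_N:=\bigcup_{u'\in\Gamma}\Lambda_{4N}(4Nu')$.
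\end{Proposition}

\begin{proof}
Put $\eta:=\min(\la,(\mu-\la)/(600(K+1)))$ and $q:=d2^d$. Choose $\delta>0$ with
\begin{equation}\label{e:delta}
8(K+1)(2\delta)^{\eta/\la}\le\eps,
\end{equation}
and set $\eps_0:=(\delta/(2q))^q$. A {\em layer} will mean a Poisson process of intensity $\eta$, independent of everything else.

{\em Seeds.} For the moment let $D$ be arbitrary. Let $r\ge\max(2m,r_0,1)$ be such that the probability in \eqref{e:hyp}, with $qD$ in place of $D$, is below $\eps_0$. For $1\le i\le d$ and $\sigma\in\{-1,1\}^d$, define the {\em sector}
$$T(i,\sigma):=\{y:\ r<|y|\le Kr,\ |y_i|=|y|,\ \sigma_jy_j\ge0\mbox{ for all } j\}.$$
The $q$ sectors are images of one another under symmetries of the model, and they cover $\Lambda_{Kr}\setminus\Lambda_r$. By the Harris--FKG inequality, $\Pr[e_{\cC_{m,r}}(T)<D]\le\eps_0^{1/q}$ for each sector $T$. Hence with probability at least $1-\delta/2$ we have $e_{\cC_{m,r}}(T)\ge D$ for all $T$.

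Given a finite set $\zeta$ of vertices in $\Lambda_m$, let $C$ be the union of the clusters of $G(\zeta\cup(\cH_\la\cap\Lambda_r))$ that meet $\zeta$. Call $\zeta$ {\em good} if, with probability at least $1-\delta$, we have $e_C(T)\ge D$ for all $T$. Supersets of good sets are good. If $\zeta$ is an independent copy of $\cH_\la\cap\Lambda_m$ then $C$ dominates $\cC_{m,r}$, so by Markov's inequality $\zeta$ is good with probability at least $\frac12$.

Call the cubes $\Lambda_m(z)$, $z\in2m\Z^d$, {\em cells}, and divide each into equal subcubes of side at most $r_0/(2d)$. The set of vertices of a layer in $\Lambda_m(z)$ is a {\em seed centred at $z$} if it is a translate by $z$ of a good set, it induces a connected graph, and it has a vertex of weight at least $w_0$ in every subcube.

A cell contains a seed with probability at least some $c_1>0$ {\em that depends on neither $D$ nor $r$}. To see this, split the layer into two halves of intensity $\eta/2$, and choose $n$ with $\Pr[\#(\cH_\la\cap\Lambda_m)>n]\le\frac14$. Comparing Poisson densities, the first half is good and has at most $n$ points with probability at least $\frac14(\eta/(2\la))^n$. With a fixed positive probability, the second half has exactly one vertex in each subcube, and all of these have weight at least $w_0$. By \eqref{e:A1}, the union is then connected with a probability bounded below in terms of $n$, $p_0$ and the number of subcubes.

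Let $\zeta$ be a seed centred at $z$, and let $T$ be a sector. Let $\Sigma$ be the union of the seeds of a new layer in the cells that meet $z+T$. We claim that, for some $c_2>0$ depending on neither $D$ nor $r$,
\begin{equation}\label{e:bridge}
\Pr[\mbox{there is no bridge from $\zeta$ to $\Sigma$ in $\cH_\la\cap\Lambda_{Kr}(z)$}]\le\delta+e^{-c_2D}.
\end{equation}
Indeed, with probability at least $1-\delta$ the cluster $C$ of $\zeta$ in $\Lambda_r(z)$ has $e_C(z+T)\ge D$. Condition on such a $C$. The number of neighbours of $C$ in the part of $z+T$ lying in a cell $Q$ is Poisson with mean $\la a_Q$, where $a_Q\le(2m)^d$ and $\sum_Qa_Q\ge D$. If $Q$ contains a seed, each of these neighbours is adjacent to it with probability at least $p_0$. So there is no bridge with probability at most
$$\prod_Q\bigl(1-c_1(1-e^{-\la p_0a_Q})\bigr)\le e^{-c_2D}.$$

Now fix $D$ so that $e^{-c_2D}\le\delta$. Then fix $r$ as above, so large that with probability at least $1-\eps$ a layer has a seed in one of the cells contained in $\Lambda_r$. Put $N:=(K+1)r$. For the rest of the proof we use only edges of length at most $2dN$, that is, we replace $\phi$ by $\phi^{2dN}$. This does not affect \eqref{e:bridge}.

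{\em One step.} The algorithm maintains a finite connected set $\xi$ of vertices, such that the following holds given the past. The unexplored vertices of $\cH_\la$ form a Poisson process of intensity at least $\la(1-f_\xi)$, and the edges among them and to unused layers have not been examined. Initially $\xi$ is a seed in $\Lambda_r$, taken from a first layer.

Suppose that $\xi$ contains a seed centred at $z$, and that $T$ is a sector. A {\em step} from $z$ into $T$ uses two new layers. From the first, form $\Sigma$ as above. From the second, take the set $\cN$ of neighbours of $\xi$ in $U:=\Lambda_{Kr}(z)$. Grow the cluster of $\cN$ sequentially among the unexplored vertices of $\cH_\la\cap U$, and add it to $\xi$. If some vertex just added is adjacent to a seed in $\Sigma$, add one such seed to $\xi$ and call the step {\em successful}.

The intensity of unexplored vertices is reduced only by factors $1-\phi$ belonging to vertices just added to $\xi$, so the stated property persists. Apply Lemma \ref{l:sprinkle} conditionally on $\Sigma$, and then Jensen's inequality and \eqref{e:bridge}. We find that, given the past, the step fails with probability at most $(2\delta)^{\eta/\la}$.

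The step takes place inside $\Lambda_N(z)$. If $T=T(i,\sigma)$, the centre $z'$ of the new seed satisfies
$$r/2\le\sigma_i(z'_i-z_i)\le N,\qquad 0\le\sigma_j(z'_j-z_j)\le N\quad(j\ne i).$$
For the second lower bound, note that $\sigma_j(z'_j-z_j)$ is at least $-m$ and is a multiple of $2m$.

{\em Steering.} Call $0\in\Gamma$ {\em occupied} if the initial seed exists. Each occupied site $u$ will have a seed in $\xi$ with centre in $\Lambda_N(4Nu)$. To test a bond from $u$ to an unoccupied neighbour $u\pm e_i\in\Gamma$, take successive steps from this seed into sectors $T(i,\sigma)$. Here $\sigma_i=\pm1$ points towards the neighbour, and for $j\ne i$ the sign $\sigma_j$ points from the current centre towards $4Nu_j$. Then the coordinates $j\ne i$ stay within $N$ of $4Nu_j$.

After at most $8(K+1)$ successful steps we reach a seed centred in $\Lambda_N(4N(u\pm e_i))$, and we declare $u\pm e_i$ occupied. If a step fails, we abandon the bond. By \eqref{e:delta}, each test succeeds with conditional probability at least $1-\eps$. Hence, given that $0$ is occupied, the occupied set dominates the cluster of $0$ in $\Gamma$ under ${\bf P}_{1-\eps}$.

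A test from $u$ uses at most $16(K+1)$ layers, and only inside $\Lambda_{4N}(4Nu)$. Each point of $\R^d$ lies in at most nine of these boxes, and there are four bonds at each site. The layers therefore have total intensity at most $(576(K+1)+1)\eta\le\mu-\la$ everywhere, and we may regard $\xi$ as a subset of $\cH_\mu\cap\Gamma_N$. This gives \eqref{e:conc}. Taking $\Gamma=\Z^2$, and using $1-\eps>\frac12$, we obtain with positive probability an infinite cluster in $S_{8N}$ with edges of length at most $2dN$. Thus $\mu\ge\ls$.
\end{proof}

\section{Second algorithm: distant exits}\label{s:far}

Seen from far away, a finite set $C$ of vertices is described by its weights. Define
$$b_C(\ell,w):=1-\prod_{(x,v)\in C}(1-\phi(\ell,v,w)),\qquad I_C(A):=\int_Ab_C(|y|,w)\,\nu(dy\,dw).$$
We split the vertices outside $\Lambda_\rho$ into {\em light} and {\em heavy} ones:
\begin{align*}
\cL_{K,\rho}&:=\{(y,w):|y|>\rho,\ w\le|y|^d/K\},\\
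\cW_{K,\rho}&:=\{(y,w):|y|>\rho,\ w>|y|^d/K\}.
\end{align*}

\begin{Proposition}\label{p:far}
Suppose $\la<\ls$, and let $a\in(0,1)$. Then there is an integer $K\ge4d$ such that $\Pr[I_{\cC_r}(\cL_{K,Kr})\ge K]<a$ for all $r\ge1$.
\end{Proposition}

\begin{proof}
Fix $\eta>0$ with $\la+\eta<\ls$, and let $\Po$ be a Poisson process of intensity $\eta$, independent of $\cH_\la$. Let $n$ be a large integer, depending only on $d$, $\eta$ and $a$. Set
$$k:=\lceil\log_2(6n)\rceil,\qquad \beta:=a/(30k),\qquad K:=\max(2\cdot4^dn,\ 4d\,2^k).$$
Note that $\beta$ is of order $1/\log n$. Suppose that the conclusion fails for some $r$. We shall show that $\la+\eta\ge\ls$, a contradiction.

{\em Choice of scales.} For $\ell\in\{Kr,2Kr,4Kr,\ldots\}$ put
$$g_\ell(C):=\ell^d\int_1^\infty b_C(\ell,w){\bf 1}_{\{w\le\ell^d/n\}}\,w^{-2}dw.$$
Splitting $\cL_{K,Kr}$ into the shells $\ell<|y|\le2\ell$ gives $I_C(\cL_{K,Kr})\le4^d\sum_\ell g_\ell(C)$. Hence there exists $J$ such that the sum $g(C)$ of the first $kJ$ terms $g_\ell(C)$ satisfies $\Pr[g(\cC_r)\ge n]\ge a/2$.

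Divide these $kJ$ scales into $k$ geometric progressions of ratio $2^k$. For one such progression $\ell_1<\cdots<\ell_J$, the quantities
$$h_j(C):=\frac{g_{\ell_j}(C)}{\max(n,g(C))},\qquad p_j:=\E h_j(\cC_r)\qquad(1\le j\le J)$$
satisfy
\begin{equation}\label{e:h}
\sum_jh_j\le1,\qquad\sum_jp_j\ge\frac a{2k}=15\beta.
\end{equation}
Put $s_j:=\ell_j/(4d)$ for $j\ge1$, and $s_0:=2^{-k}s_1$. Then $s_0\ge r$ and $s_j\ge6ns_{j-1}$.

{\em Structures.} For $0\le j\le J$ we define a {\em $j$-structure} grown from a root vertex located at $x$. Once a vertex has been chosen as a root, we treat it as having weight $1$; by monotonicity this only discards edges. A $0$-structure, also called a {\em unit}, is the cluster of the root in the graph on the root and $\cH_\la\cap\Lambda_r(x)$.

Let $j\ge1$. Let $C$ be a $(j-1)$-structure, and let $B$ be an unexplored cube of side $2s_j$ such that $|x'-y|\le4s_j$ for all $x'\in C$ and $y\in B$. To {\em search $B$ from $C$}, cut $B$ into $n$ equal slices perpendicular to $e_2$. The {\em core} of a slice is the concentric box with half its side lengths. Treat the slices in turn. Scan the core in order of increasing first coordinate, until a vertex of $\Po$ adjacent to $C$ is found. If there is one, call the slice {\em open}, and grow a $(j-1)$-structure from that vertex.

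To grow a $j$-structure from a root at $x$, first grow a $(j-1)$-structure $C$ from it, and then search $\Lambda_{s_j}(x+2s_je_1)$ from $C$. The $j$-structure is the union of $C$ and the structures found in the search. It is connected, and is a disjoint union of units.

By induction, growing a $j$-structure examines $\cH_\la$ only in $\Lambda_{3s_j}(x)$, and examines $\Po$ only in the part of that box with first coordinate greater than $x_1$. A core is at distance at least $s_j/(2n)\ge3s_{j-1}$ from the boundary of its slice, so a structure grown in a slice stays inside it. Also $\Lambda_{3s_{j-1}}(x)$ misses the cube being searched. Consequently each structure, at the moment it is started, is up to translation a fresh copy independent of the past. In particular the units $U_1,U_2,\ldots$ of the $J$-structure grown from $\0$, listed in order of creation, are up to translation an initial segment of an i.i.d.\ sequence of copies of $\cC_r$. We extend the list to an infinite i.i.d.\ sequence.

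For a structure $C$, let $Z_j(C)$ be the sum of $h_j(U)$ over its units $U$. We claim that in a search from the $(j-1)$-structure $C$, the slices are open independently, each with probability at least
\begin{equation}\label{e:open}
c\min(1,Z_j(C)),
\end{equation}
where $c=c(d,\eta)\in(0,1)$. This is the point at which lightness is used.

To prove the claim, put $\sigma(w):=\sum_Ub_U(\ell_j,w)$. This is nondecreasing, and $b_C(\ell_j,w)\ge\frac12\min(1,\sigma(w))$. Let $w^*:=\ell_j^d/n$; we may assume $w^*\ge1$, since otherwise $Z_j(C)=0$. If $\sigma(w^*)\ge1$, integrate over $w\ge w^*$. If not, integrate over $w\le w^*$. In either case
$$\ell_j^d\int_1^\infty b_C(\ell_j,w)w^{-2}dw\ \ge\ \tfrac12\min\Bigl(n,\sum_Ug_{\ell_j}(U)\Bigr)\ \ge\ \tfrac n2\min(1,Z_j(C)).$$
A core has volume $s_j^d/n$, and all the relevant $\|\cdot\|$-distances are at most $4ds_j=\ell_j$. So the number of vertices of $\Po$ in a core that are adjacent to $C$ is Poisson with mean at least $\frac\eta2(4d)^{-d}\min(1,Z_j(C))$. This gives \eqref{e:open}.

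{\em Concentration on one scale.} Let $C_j$ be the $j$-structure grown from $\0$, and let $X_j$ be its number of units. We now show that
\begin{equation}\label{e:rich}
\Pr[Z_j(C_{j-1})\ge\beta]\ge\beta\qquad\mbox{for some } j\in\{1,\ldots,J\}.
\end{equation}
Suppose not. Since $h_j(U_1)\le\min(1,Z_j(C_{j-1}))$, we then have $p_j\le2\beta$ for all $j$. Let $j_0$ be the least index with $\sum_{j\le j_0}p_j\ge10\beta$. By \eqref{e:h},
$$\sum_{j>j_0}p_j\ge3\beta,\qquad\Pr\Bigl[\sum_{j\le j_0}h_j(U_1)\ge5\beta\Bigr]\ge5\beta.$$
Condition on a unit $U_1$ for which the last event occurs. By \eqref{e:open}, the number of open slices in the searches from $C_0,\ldots,C_{j_0-1}$ dominates a sum of independent Bernoulli variables with total mean at least $5c\beta n$. Put $n_i:=2^i\lceil c\beta n\rceil$. For large $n$, Chebyshev's inequality gives
\begin{equation}\label{e:start}
\Pr[X_{j_0}\ge n_0]\ge4\beta.
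\end{equation}
As $\beta$ is of order $1/\log n$, we may also take $n$ so large that
\begin{equation}\label{e:sums}
\sum_{i\ge0}\Bigl(\frac1{\sqrt{n_i}}+\frac4{\beta n_i}\Bigr)\le\beta,\qquad
\sum_{i\ge0}\Bigl(\frac{144}{\beta^2\sqrt{n_i}}+e^{-c\beta^2\sqrt{n_i}/4}\Bigr)\le\beta.
\end{equation}

We shall construct an infinite sequence $j_0<j_1<\cdots$ in $\{1,\ldots,J\}$ with $\Pr[X_{j_i}\ge n_i]\ge3\beta$, which is absurd. Suppose that $j_0,\ldots,j_i$ have been found. For $j>j_i$ put
$$Y_j:=\sum_{l\le n_i}h_j(U_l),$$
so that ${\rm Var}\,Y_j\le\E Y_j=n_ip_j$. On $\{X_{j_i}\ge n_i\}$, the variable $Y_j$ is determined by the growth of $C_{j_i}$, and $Z_j(C_{j-1})\ge Y_j$. If $n_ip_j>4/\beta$, then $\Pr[Y_j<2/\beta]\le\beta$ by Chebyshev's inequality, and \eqref{e:rich} would hold. Therefore
\begin{equation}\label{e:small}
n_ip_j\le4/\beta\qquad(j>j_i).
\end{equation}

Let $j_{i+1}$ be the least index for which
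$$T_i:=n_i\sum_{j_i<j\le j_{i+1}}p_j\ge\sqrt{n_i}.$$
By \eqref{e:small} at the earlier stages, the block $(j_l,j_{l+1}]$ with $l<i$ used up at most $n_l^{-1/2}+4/(\beta n_l)$ of the sum $\sum_{j>j_0}p_j\ge3\beta$. So $j_{i+1}$ exists, by \eqref{e:sums}.

Put $F:=\sum_{j_i<j\le j_{i+1}}\min(1,Y_j)$. By the Cauchy--Schwarz inequality and \eqref{e:small},
$$\E\min(1,Y_j)\ge\E\frac{Y_j}{1+Y_j}\ge\frac{(\E Y_j)^2}{\E Y_j+\E Y_j^2}\ge\frac{\E Y_j}{2+\E Y_j}\ge\frac\beta6\,\E Y_j,$$
so $\E F\ge\beta T_i/6$. Omitting $U_l$ changes $F$ by at most $\sum_{j_i<j\le j_{i+1}}h_j(U_l)\le1$. Hence ${\rm Var}\,F\le T_i$ by the Efron--Stein inequality, and
$$\Pr[F<\beta T_i/12]\le144/(\beta^2T_i).$$

Now let $j_i<j\le j_{i+1}$, and suppose $X_{j_i}\ge n_i$. Given the growth of $C_{j-1}$, the first slice in the search from $C_{j-1}$ is open and yields at least $n_i$ new units with probability at least $3c\beta\min(1,Y_j)$. This uses \eqref{e:open} and $\Pr[X_{j-1}\ge n_i]\ge3\beta$. One such success doubles $n_i$, so
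$$\Pr[X_{j_i}\ge n_i,\ X_{j_{i+1}}<n_{i+1}]\le\E e^{-3c\beta F}\le\frac{144}{\beta^2\sqrt{n_i}}+e^{-c\beta^2\sqrt{n_i}/4}.$$
Summing these bounds, and using \eqref{e:start} and \eqref{e:sums}, gives $\Pr[X_{j_{i+1}}\ge n_{i+1}]\ge3\beta$. This completes the induction and proves \eqref{e:rich}.

{\em Percolation.} Fix $j$ as in \eqref{e:rich}, and call a $(j-1)$-structure $C$ {\em rich} if $Z_j(C)\ge\beta$. Consider the cubes $B_u:=\Lambda_{s_j}(2s_ju)$, $u\in\Z^2$. With probability at least $\beta$, the structure $C_{j-1}\subset B_0$ is rich. Whenever we have found a rich structure in $B_u$, and $B_{u'}$ is an unexplored neighbouring cube, we search $B_{u'}$ from that structure. By \eqref{e:open} and \eqref{e:rich}, the search yields a rich structure with conditional probability at least $1-(1-c\beta^2)^n$. For large $n$ this exceeds the critical probability of site percolation on $\Z^2$.

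So with positive probability we obtain an infinite connected subset of $\cH_\la\cup\Po\cup\{\0\}$ in $S_{2s_j}$, with edges of length at most $\ell_j$. As $\0$ has finite degree, it follows that $\la+\eta\ge\ls$.
\end{proof}

\section{Completing the proofs}

We first deduce from Proposition \ref{p:near} that, below $\ls$, an infinite cluster must have many distant exits.

\begin{Lemma}\label{l:distant}
Suppose $\la<\ls$. Then for every integer $K\ge2$ and every $b>0$,
$$\Pr[\0\lra\infty,\ e_{\cC_r}(\Lambda_{Kr}^c)\le b]\to0\quad\mbox{as } r\to\infty.$$
\end{Lemma}
\begin{proof}
Suppose that this probability is at least $a>0$ along a sequence $r_i\to\infty$. Take $\mu\in(\la,\ls)$, and let $\eps_0$ be given by Proposition \ref{p:near} with $\eps=\frac13$. Choose $m$ so that $\Pr[\{\Lambda_m\lra\infty\}^c]<a\eps_0/2$.

Let $C'$ be the union of the finite clusters of $G(\cH_\la)$ that meet $\Lambda_m$. By uniqueness of the infinite cluster, on $\{\0\lra\infty\}$ we have $\cC_{m,r}\subseteq\cC_r\cup C'$ for all large $r$. Also $e_{C'}(\Lambda_r^c)\to0$ almost surely. So for large $i$ the decreasing event $\{e_{\cC_{m,r_i}}(\Lambda_{Kr_i}^c)\le b+1\}$ has probability at least $a/2$. By the Harris--FKG inequality, for $r=r_i$ and any $D$,
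$$\tfrac a2\,\Pr[e_{\cC_{m,r}}(\Lambda_{Kr}\setminus\Lambda_r)\le D]\le\Pr[e_{\cC_{m,r}}(\Lambda_r^c)\le D+b+1].$$
By Lemma \ref{l:exits}, the limit superior of the right side is less than $a\eps_0/2$. Thus \eqref{e:hyp} holds, and $\mu\ge\ls$, a contradiction.
\end{proof}

If $C\subset\Lambda_r$ and $|y|>2r$, then $f_C(y,w)\le b_C(|y|/2,w)$. Hence $e_C(\Lambda_{2\rho}^c)\le2^dI_C(\Lambda_\rho^c)$ for $\rho\ge r$. Now suppose $\la<\ls$, let $a\in(0,1)$, and take $K$ from Proposition \ref{p:far}. Combining that proposition with Lemma \ref{l:distant} gives, for every integer $K'\ge K$ and every $b$,
\begin{equation}\label{e:heavy}
\limsup_{r\to\infty}\Pr[\0\lra\infty,\ I_{\cC_r}(\cW_{K,K'r})\le b]\le a.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $\theta(\la)=0$ then $\Pr[H_r>0]\to0$, so $\lh\ge\la_c$. It therefore suffices to prove the second assertion, which shows that $\lh\le\la$ for every $\la\in(\la_c,\ls)$.

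Let $C\subset\Lambda_r$ with $r\ge1$, let $|y|>Kr$, and put $y':=y/(2d)$. Then $|y'|>2r$, and $\|y'-x\|\le|y|$ for all $x\in\Lambda_r$. So $b_C(|y|,w)\le f_C(y',w)$. Since $f_C(y',w)$ is nondecreasing in $w$,
$$\int_{1\vee(|y'|^d/K)}^\infty f_C(y',w)w^{-2}dw\le K\int_{|y'|^d}^\infty f_C(y',w)w^{-2}dw.$$
It follows that
$$I_C(\cW_{K,Kr})\le(2d)^dK\,e_C\bigl(\{(y,w):|y|>2r,\ w\ge|y|^d\}\bigr).$$
Given $\cC_r$, the variable $H_r$ is Poisson, with mean $\la$ times the last factor evaluated at $C=\cC_r$. By \eqref{e:heavy}, $\limsup_r\Pr[\0\lra\infty,\ H_r\le b]\le a$ for every $b$. As $a$ is arbitrary, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:suff}]
Suppose that $\la<\ls$ and $\theta:=\theta(\la)>0$. We derive a contradiction in each case.

(a) Let $c>0$ be the left side of \eqref{e:nohub}, and let $\eps>0$. For some $m$ there is an event $E$, determined by the graph on $(\cH_\la\cap\Lambda_m)\cup\{\0\}$, whose symmetric difference with $\{\0\lra\infty\}$ has probability at most $\eps$. For $r>m$, it is independent of the event that no hub outside $\Lambda_{2r}$ has a neighbour in $\Lambda_r\setminus\Lambda_m$. The probability that $\0$ or a vertex in $\Lambda_m$ has a neighbour outside $\Lambda_{2r}$ tends to zero. Hence
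$$\limsup_{r\to\infty}\Pr[\0\lra\infty,\ H_r=0]\ge(\theta-\eps)c-\eps.$$
For small $\eps$ this contradicts Theorem \ref{t:main}.

(b) Take $a:=\theta/4$ and $K$ as in \eqref{e:heavy}. Fix $t\ge1$ with $At^{\gamma-1}\le\frac12$. The map $\Theta(y,w):=(t^{\gamma/d}y,tw)$ multiplies $\nu$ by $t^{\gamma-1}$.

Let $C$ be a nonempty finite set of vertices with weights at most $w_1:=\rho^d/(Kt)$. For $q_i\in[0,1]$, the function $s\mapsto1-\prod_i(1-sq_i)$ is concave on $[0,1]$. So \eqref{e:scale} gives
$$b_C(t^{\gamma/d}\ell,tw)\le A\,b_C(\ell,w)\qquad(w\ge w_1).$$
All points of $\Theta^{-1}\cW_{K,\rho}$ have $w>w_1$, and those in $\Lambda_\rho$ form a set of $\nu$-measure at most $2^dKt$. Therefore
$$I_C(\cW_{K,\rho})\le\tfrac12I_C(\Theta^{-1}\cW_{K,\rho})\le\tfrac12\bigl(I_C(\cW_{K,\rho})+I_C(\cL_{K,\rho})+2^dKt\bigr).$$
These integrals are finite by \eqref{e:A2}, so
$$I_C(\cW_{K,\rho})\le I_C(\cL_{K,\rho})+2^dKt.$$

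Now take $\rho=K'r$, with $K'\ge K$ so large that $(K')^d\ge Kt\max(1,2^d\la/a)$. Then with probability at least $1-a$, all weights in $\cC_r$ are at most $w_1$. By Proposition \ref{p:far}, $I_{\cC_r}(\cW_{K,K'r})\le K+2^dKt$ with probability at least $1-2a$. Together with \eqref{e:heavy} this gives $\theta\le3a$, which is false.
\end{proof}

\section{Counterexamples}\label{s:counter}

Let $\kappa$ be the volume of the unit ball of $\|\cdot\|$, and let $\eps\in(0,1]$. Let $R$ be positive and nondecreasing, with
\begin{equation}\label{e:R}
R(w)^d\le\eps w,\qquad\tau(w):=\kappa\int_1^wR(u)^du^{-2}du\to\infty\quad\mbox{as } w\to\infty.
\end{equation}
Let $\Delta:[0,\infty)\to[0,\infty)$ be nondecreasing, with at most linear growth. Define $F$ by $\tau(F(v))=\tau(v)+\Delta(\tau(v))$, and set
\begin{equation}\label{e:phi}
\phi(r,v,w):={\bf 1}\bigl\{r\le R\bigl(\min(v\vee w,F(v\wedge w))\bigr)\bigr\}.
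\end{equation}
Thus a vertex of weight $w$ attaches to the lighter vertices within distance $R(w)$, except that its range is reduced for those that are very much lighter.

The monotonicity conditions, \eqref{e:A1} and \eqref{e:range} are clear. The mean number of heavier neighbours of a vertex of weight $v$ is at most $\la(\Delta(\tau(v))+\kappa\eps)$. This is $O(1+\log v)$, so \eqref{e:A2} holds.

\begin{Lemma}\label{l:climb}
If $\int_0^\infty e^{-\la\Delta(t)}dt<\infty$, then $\theta(\la)>0$.
\end{Lemma}
\begin{proof}
Start from an extra vertex $(x_0,u_0)$. Given $(x_i,u_i)$, let $(x_{i+1},u_{i+1})$ be the lightest vertex $(x,u)$ of $\cH_\la$ with $u>u_i$ and $\|x-x_i\|\le R(u)$. This search examines only weights in $(u_i,u_{i+1}]$. Hence the increments of $t_i:=\tau(u_i)$ are independent exponential variables of rate $\la$.

The $i$th and $(i+1)$st vertices are adjacent unless $t_{i+1}-t_i>\Delta(t_i)$. The mean number of such exceptions is
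$$e^{-\la\Delta(t_0)}+\la\int_{t_0}^\infty e^{-\la\Delta(t)}dt,$$
which is less than $1$ if $u_0$ is large. So $G(\cH_\la)$ contains an infinite path with positive probability.
\end{proof}

The next lemma is an application of the method of \cite{Go08}. Let $\pi(r)$ be the probability that $\Lambda_r$ is joined to $\Lambda_{2r}^c$ by a path of edges of length at most $r$.

\begin{Lemma}\label{l:sub}
There exists $c_0=c_0(d)\in(0,1)$ such that the following hold if $\la\eps\le c_0$.

(i) For every $M$, almost surely $G(\cH_\la,\phi^M)$ has no infinite cluster, and if $d\ge3$ neither has $G(\cH_\la\cap S_M,\phi)$.

(ii) If $R(w)^d=\eps w/(1+\log w)$, then $\pi(r)=O(1/\log r)$, and $s^{-d}L_1(s)\to0$ in probability.
\end{Lemma}
\begin{proof}
Let $G'$ be $G(\cH_\la)$ or either graph in (i). Define $\pi'(r)$ like $\pi(r)$, but for $G'$ and with a supremum over the centre of the boxes. Let $\beta(r)$ be the supremum over $x$ of the probability that $G'$ has an edge longer than $r$ inside $\Lambda_{30r}(x)$. The heavier end of such an edge has $R(w)>r$, so $w>r^d/\eps$. Thus $\beta(r)\le60^d\la\eps$.

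A crossing at scale $10r$ can be taken to lie in $\Lambda_{30r}$. If its edges have length at most $r$, it visits both $\Lambda_{11r}\setminus\Lambda_{10r}$ and $\Lambda_{20r}\setminus\Lambda_{19r}$. Cover each of these shells by a bounded number of boxes $\Lambda_r(z)$ centred in it. We obtain two crossings at scale $r$, determined by disjoint boxes $\Lambda_{3r}(z)$. So for some $C=C(d)$,
$$\pi'(10r)\le C\pi'(r)^2+\beta(r).$$
Also $\pi'(r)\le\la(2r)^d$, which handles small $r$. If $c_0$ is small, induction gives $\pi'(r)\le1/(2C)$ for all $r$, and hence
\begin{equation}\label{e:contract}
\pi'(10r)\le\tfrac12\pi'(r)+\beta(r).
\end{equation}

(i) For the truncated graph, $\beta(r)=0$ when $r\ge M$. So $\pi'(r)\to0$, which excludes an infinite cluster. For the slab, $\beta(r)=O(r^{2-d})$, and again $\pi'(r)\to0$. An edge longer than $r$ with an end in $\Lambda_{2r}$ has a heavier end $(y,w)$ with $R(w)\ge\max(r,|y|/3)$. The mean number of such vertices in $S_M$ is at most
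$$\la\eps\int_{S_M}\max(r,|y|/3)^{-d}dy=O(r^{2-d}).$$
Thus the probability that $\Lambda_r\lra\Lambda_{2r}^c$ in the slab tends to zero.

(ii) Here $\beta(r)=O(1/\log r)$ for $G'=G(\cH_\la)$, and \eqref{e:contract} gives the bound on $\pi$. Fix $\delta>0$, and cover $\Lambda_s$ by a bounded number of boxes $\Lambda_{\delta s}(z)$. With probability tending to one, $\Lambda_s$ contains no edge longer than $\delta s$, and there is no crossing at scale $\delta s$ around any of the points $z$. Each component of $G(\cH_\la\cap\Lambda_s)$ then lies in some $\Lambda_{2\delta s}(z)$. Hence $\Pr[L_1(s)>2\la(4\delta s)^d]\to0$, and $\delta$ is arbitrary.
\end{proof}

The model \eqref{e:simple} is the case $R(w)^d=w$, $\Delta(t)=t$. The two lemmas show that it has $\la_c=0$ and $\ls\ge c_0$.

\begin{proof}[Proof of Theorem \ref{t:counter}]
Take $\eps:=c_0/2$ and
$$\Delta(t):=\log(e+t)+2\log\log(e+t),$$
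so that $\int_0^\infty e^{-\Delta(t)}dt<\infty$.

(a) Replace $R(w)^d$ by $\min(R(w)^d,\eps w)$. The integral still diverges. Indeed, either the function is unchanged for large $w$, or $R(w)^d\ge\eps w$ for arbitrarily large $w$, and each such $w$ contributes at least $\eps/2$ on $[w,2w]$. So \eqref{e:R} holds, and Lemmas \ref{l:climb} and \ref{l:sub} apply to \eqref{e:phi}.

(b) Take $R(w)^d:=\eps w/(1+\log w)$, so that $\tau(w)=\kappa\eps\log(1+\log w)$. In view of the two lemmas, it remains to show that there is no infinite cluster when $\la<1$.

Put $v_0:=1$, $v_{n+1}:=F(v_n)$, $t_n:=\tau(v_n)$ and $r_n:=R(v_n)$. Since $t_{n+1}=t_n+\Delta(t_n)$, we have $n\le t_n=O(n\log n)$. In particular $\log v_n$ and $\log r_n$ grow at least exponentially. Consider three events.
\begin{itemize}
\item[$E_n$:] No vertex $(y,w)$ has $v_n<w\le v_{n+1}$ and $\|y\|\le R(w)+2dr_n$.
\item[$E'_n$:] No vertex $(y,w)$ has $w>v_{n+1}$ and $\|y\|\le(2d+1)r_{n+1}$.
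\item[$E''_n$:] No path of edges of length at most $r_n$ joins $\Lambda_{r_n}$ to $\Lambda_{2r_n}^c$.
\end{itemize}
The events $E'_n$ and $E''_n$ fail with probabilities $O(1/\log v_{n+1})$ and $O(1/\log r_n)$. These are summable, so almost surely both occur for all large $n$.

For $w\ge v_n$ we have $(R(w)+2dr_n)^d\le R(w)^d+Cr_nR(w)^{d-1}$, with $C=C(d)$. By \eqref{e:R},
$$r_n\int_{v_n}^\infty R(w)^{d-1}w^{-2}dw\le d\eps.$$
Hence, for some $c>0$,
$$\Pr[E_n]\ge c\,e^{-\la\Delta(t_n)}\ge n^{-\la-o(1)}.$$
The events $E_n$ involve disjoint sets of weights, so they are independent. As $\la<1$, infinitely many of them occur almost surely.

Suppose that $E_n\cap E'_n\cap E''_n$ occurs. By \eqref{e:phi} and the first two events, no vertex in $\Lambda_{2r_n}$ of weight at most $v_n$ has a neighbour of weight greater than $v_n$. Edges between vertices of weight at most $v_n$ have length at most $r_n$. By $E''_n$, the cluster of any vertex in $\Lambda_{r_n}$ of weight at most $v_n$ therefore lies in $\Lambda_{2r_n}$. Since this happens for infinitely many $n$, all clusters are finite.
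\end{proof}

These examples also show that Theorem \ref{t:suff} is sharp. In the example of part (b), $R(w)^d/w$ is nonincreasing, so \eqref{e:scale} holds with $\gamma=A=1$.

As for \eqref{e:nohub}, keep $\eps$ and $\Delta$ as in the last proof, let $\la=1$, and take $R(w)^d=\eps W_k$ on $[W_k,W_{k+1})$, where $W_0=1$ and $W_{k+1}\ge2W_k$. Each such interval contributes between $\kappa\eps/2$ and $\kappa\eps$ to $\tau$. So \eqref{e:R} holds, the slab theorem fails, and $\tau$ grows as slowly as we please.

For $r\ge1$, with probability $e^{-2^d}$ all weights in $\Lambda_r$ are at most $r^d$. In that case, a vertex $(y,w)$ outside $\Lambda_{2r}$ with a neighbour in $\Lambda_r$ must have $w>r^d$ and $|y|\le2R(\min(w,F(r^d)))$. The probability in \eqref{e:nohub} is therefore at least $\exp(-C(1+\Delta(\tau(r^d))))$, for a constant $C$. By choice of $(W_k)$, this eventually exceeds any prescribed function tending to zero.

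\section{The giant component}\label{s:giant}

Let $\vartheta(\la)$ be the mean number of vertices of the infinite cluster per unit volume. One usually expects $(2s)^{-d}L_1(s)\to\vartheta(\la)$ throughout the supercritical phase. For the unweighted model of finite range, see \cite{P22,KP,P25}. In general the relevant threshold is $\ls$ rather than $\la_c$.

\begin{Theorem}\label{t:giant}
Let $d\ge2$ and let $\phi$ be any connection function.

(i) If $\la>\ls$, then $(2s)^{-d}L_1(s)\to\vartheta(\la)$ and $s^{-d}L_2(s)\to0$ in $L^1$ as $s\to\infty$.

(ii) If $\la<\ls$ and $\theta(\la)>0$, then $\limsup_{s\to\infty}(2s)^{-d}\E L_1(s)<\vartheta(\la)$.
\end{Theorem}

\begin{proof}
Let $V_s$ be the number of vertices of the infinite cluster in $\Lambda_s$. By the ergodic theorem, $(2s)^{-d}V_s\to\vartheta(\la)$ in $L^1$. Let $L'_s$ be the largest order of a component of $G(\cH_\la\cap\Lambda_s)$ contained in the infinite cluster, and $L''_s$ the largest order of any other component contained in a finite cluster. For each $k$, the number $L''_s$ is at most $k$ plus the number of vertices in $\Lambda_s$ lying in finite clusters of order greater than $k$. Hence $\E L''_s=o(s^d)$. Also
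$$L_1(s)=\max(L'_s,L''_s),\qquad L_2(s)\le\max(V_s-L'_s,L''_s).$$

(i) It suffices to show that $\E(V_s-L'_s)^2=o(s^{2d})$. Choose $\la'\in(\ls,\la)$ and $M\ge r_0$ such that $G(\cH_{\la'},\phi^M)$ has an infinite cluster. Let $\eps>0$ be small. For $\phi^M$ and $r\ge M$ we have $e_{\cC_{m,r}}(\Lambda_{2r}^c)=0$. So by Lemma \ref{l:exits}, condition \eqref{e:hyp} holds at intensity $\la'$ with $K=2$ and $m$ large. Let $N$ be given by Proposition \ref{p:near} with $\mu=\la$.

Tile $\R^d$ by the cubes $Q_z:=\Lambda_{2N}(z)$, $z\in4N\Z^d$. Call $Q_z$ {\em tidy} if the vertices of the infinite cluster in $Q_z$ are all connected within $\Lambda_{N'}(z)$, and every finite cluster meeting $Q_z$ lies in $\Lambda_{N'}(z)$. By uniqueness, we can choose $N'\ge4N$ so that a tile is tidy with probability at least $1-\eps$. Below, $C$ denotes constants depending only on $d$ and $\la$.

Under ${\bf P}_{1-\eps}$, any two sites of a square in $\Z^2$ are connected within the square with probability at least $1-C\eps$. This is the Peierls argument: a dual path or circuit of length $k$ that separates them passes within distance $Ck$ of one of them. Hence by \eqref{e:conc} and symmetry, if $z,z'\in\Lambda_{s-N'}$ differ in just one coordinate, then $Q_z\lra Q_{z'}$ in $\Lambda_s$ with probability at least $1-C\eps$.

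Now let $z,z'\in\Lambda_{s-N'}$ differ by more than $2N'$ in every coordinate. Pass from $Q_z$ to $Q_{z'}$ through a sequence of $d+1$ tiles, changing one coordinate at a time. With probability at least $1-C\eps$, all these tiles are tidy and consecutive ones are connected in $\Lambda_s$. By tidiness, the connecting paths then belong to the infinite cluster, and all vertices of the infinite cluster in $Q_z\cup Q_{z'}$ are connected in $\Lambda_s$.

Call an ordered pair of vertices of the infinite cluster in $\Lambda_s$ {\em bad} if they are not connected in $\Lambda_s$. By the Cauchy--Schwarz inequality, the mean number of bad pairs in $Q_z\times Q_{z'}$ is at most $C\sqrt\eps\,N^{2d}$. The pairs of tiles that we have excluded contribute $O(s^{2d-1})$ in all. As $\eps$ is arbitrary, the mean number of bad pairs is $o(s^{2d})$. But the number of bad pairs is at least $V_s(V_s-L'_s)\ge(V_s-L'_s)^2$.

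(ii) If the conclusion fails, then $\E(V_s-L'_s)=o(s^d)$ along a sequence $s\to\infty$. Along this sequence, with probability tending to one, the graph in $\Lambda_s$ has a unique largest component, and it contains all but $o(s^d)$ of the vertices of the infinite cluster in $\Lambda_s$.

Declare a bond $uu'$ of $\Z^2$ open if the graphs in $\Lambda_s(su)$ and $\Lambda_s(su')$ have unique largest components, and these share a vertex. The two boxes overlap in half their volume, and $\vartheta(\la)>0$. So a bond is open with probability tending to one. The states of the bonds have a finite range of dependence that does not depend on $s$. By \cite{LSS97}, for large $s$ in the sequence they dominate supercritical bond percolation. This gives an infinite cluster in $S_{2s}$ with edges of length at most $2ds$. Hence $\la\ge\ls$, a contradiction.
\end{proof}

\begin{Corollary}
Under either condition of Theorem \ref{t:suff}, the conclusions of Theorem \ref{t:giant}(i) hold for all $\la>\la_c$.
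\end{Corollary}

\begin{thebibliography}{99}

\bibitem{AN86} Aizenman, M. and Newman, C. M. (1986). Discontinuity of the percolation density in one dimensional $1/|x-y|^2$ percolation models. {\em Comm. Math. Phys.} {\bf 107}, 611--647.

\bibitem{Ba23} B\"aumler, J. (2023). Continuity of the critical value and a shape theorem for long-range percolation. arXiv:2312.04099.

\bibitem{BH25} B\"aumler, J. and Hutchcroft, T. (2025). A discontinuous percolation phase transition on the hierarchical lattice. arXiv:2512.12124.

\bibitem{Be02} Berger, N. (2002). Transience, recurrence and critical behavior for long-range percolation. {\em Comm. Math. Phys.} {\bf 226}, 531--558.

\bibitem{CL24} Chebunin, M. and Last, G. (2024). On the uniqueness of the infinite cluster and the cluster density in the Poisson driven random connection model. arXiv:2403.17762.

\bibitem{DT22} Dembin, B. and Tassion, V. (2022). Almost sharp sharpness for Poisson Boolean percolation. arXiv:2209.00999.

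\bibitem{FH25} Faggionato, A. and Hartarsky, I. (2025). Crossings and diffusion in Poisson driven marked random connection models. arXiv:2507.03965.

\bibitem{Go08} Gou\'er\'e, J.-B. (2008). Subcritical regimes in the Poisson Boolean model of continuum percolation. {\em Ann. Probab.} {\bf 36}, 1209--1220.

\bibitem{Go26} Gou\'er\'e, J.-B. (2026). On the proof of the Kozma--Nitzan conjecture. arXiv:2610.30063.

\bibitem{GHMM22} Gracar, P., Heydenreich, M., M\"onch, C. and M\"orters, P. (2022). Recurrence versus transience for weight-dependent random connection models. {\em Electron. J. Probab.} {\bf 27}.

\bibitem{GM90} Grimmett, G. R. and Marstrand, J. M. (1990). The supercritical phase of percolation is well behaved. {\em Proc. Roy. Soc. London Ser. A} {\bf 430}, 439--457.

\bibitem{HST26} Hartarsky, I., Severo, F. and Teixeira, A. (2026). Weighted isoperimetry implies percolation. arXiv:2609.07768.

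\bibitem{KP} K\"upper, N. and Penrose, M. D. (2024). Largest component and sharpness in continuum percolation. arXiv:2407.10715.

\bibitem{LP} Last, G. and Penrose, M. (2018). {\em Lectures on the Poisson Process}. Cambridge University Press.

\bibitem{LSS97} Liggett, T. M., Schonmann, R. H. and Stacey, A. M. (1997). Domination by product measures. {\em Ann. Probab.} {\bf 25}, 71--95.

\bibitem{MPS97} Meester, R., Penrose, M. D. and Sarkar, A. (1997). The random connection model in high dimensions. {\em Statist. Probab. Lett.} {\bf 35}, 145--153.

\bibitem{MS96} Meester, R. and Steif, J. E. (1996). On the continuity of the critical value for long range percolation in the exponential case. {\em Comm. Math. Phys.} {\bf 180}, 483--504.

\bibitem{M23} M\"onch, C. (2023). Inhomogeneous long-range percolation in the weak decay regime. arXiv:2303.02027.

\bibitem{M26} M\"onch, C. (2026). Exterior contact exploration for long-range percolation clusters. arXiv:2612.17574.

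\bibitem{P22} Penrose, M. D. (2022). Giant component of the soft random geometric graph. arXiv:2204.10219.

\bibitem{P25} Penrose, M. D. (2025). Supercritical phase of the random connection model. arXiv:2508.11562.

\bibitem{Sh72} Shepp, L. A. (1972). Covering the line with random intervals. {\em Z. Wahrsch. Verw. Gebiete} {\bf 23}, 163--170.

\end{thebibliography}

\end{document}
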